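\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\En}{\mathsf E_N}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Div}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{hyp}{Hypothesis}[section]
\theoremstyle{definition}
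\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{The Boltzmann--Grad Limit with Stochastic Kinetic Transport:\\
Global Convergence to Renormalized Martingale Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $N$ hard spheres of diameter $\eps$, with $N\eps^{d-1}=1$, all accelerated by the same smooth random force. On every time interval, and for all data of finite mass, energy and entropy, we prove that the empirical measure converges along subsequences to a renormalized martingale solution of the Boltzmann equation with stochastic kinetic transport. A single Brownian motion multiplying a non-constant analytic field, of any amplitude, is enough. No regularity of the limiting solution is assumed, and no molecular chaos is assumed at time zero. The result also holds for Newton's equations with a random force that is $C^\infty$ in space and time. The proof rests on the fact that a configuration with entropy of order $N$ cannot be adapted to many different continuations of the force.
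\end{abstract}

\tableofcontents

\section{Introduction}

The Boltzmann equation with stochastic kinetic transport,
\begin{equation}\label{SB}\tag{SB}
\partial_tf+v\cdot\nabla_xf+\Div_v(f\sigma_k\circ\dot\beta_k)=\B(f,f),\qquad f|_{t=0}=f_0,
\end{equation}
models a dilute gas in a random environment. The $\beta_k$ are independent Brownian motions, the $\sigma_k(x,v)$ are given fields, and the index $k$ is summed. Punshon-Smith and Smith \cite{PS} introduced this equation. For bounded integrable collision kernels they constructed global solutions, renormalized in the sense of DiPerna and Lions \cite{DL}. They interpreted \eqref{SB} as the Boltzmann--Grad limit of particles which all feel the same noise, and left that limit open. The corresponding mean field limit is due to Coghi and Flandoli \cite{CF}.

Without a force, the Boltzmann--Grad limit was established by Lanford \cite{La} for short times (see also \cite{GST}) and by Illner and Pulvirenti \cite{IP} near vacuum. Deng, Hani and Ma \cite{DHM} proved that it holds as long as the Boltzmann equation has a solution bounded by a Gaussian. Recent work treats short-range potentials on such intervals \cite{DJW,O1}, and singular data for short times \cite{Qi}. All these theorems concern regular solutions. For hard spheres and large data, the only solutions known to exist for all times are the renormalized ones, and they need not be unique \cite{O2}. Rezakhanlou \cite{Re} derived renormalized solutions from a particle system with random collisions. In his model a pair that meets collides only with a small probability, and the number of particles is correspondingly larger than $\eps^{1-d}$.

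In this article we derive \eqref{SB} from elastic hard spheres for all times and for large data. The force is smooth, does not depend on $N$, and is the same for all particles. It may be driven by one scalar process. The idea that weak external disturbances account for Boltzmann's hypothesis on the number of collisions, the Stosszahlansatz, is an old one; see Borel \cite{Bo} and Blatt \cite{Bl}. Our result is a theorem of this kind.

\subsection{Notation and statement of the main result}

Fix $d\ge2$ and $T>0$. Let $\Lambda$ be $\R^d$ or $\mathbb T^d$, and let $\X=\Lambda\times\R^d$. For $z=(x,v)$ we put $|z|^2=|x|^2+|v|^2$, omitting $|x|^2$ on the torus. The probability density proportional to $e^{-|z|^2/2}$ is denoted by $M$; note that $M\le1$. We write $\br{f,\varphi}$ for the integral of $\varphi$ against a function or measure $f$. For $\omega\in\mathbb S^{d-1}$ let
\[
v'=v-((v-v_*)\cdot\omega)\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\omega .
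\]
The hard sphere collision operator is $\B=\B^+-\B^-$, where $\B^-(f,g)=f\,\nu(g)$ and
\[
\B^+(f,g)=\iint f(v')g(v_*')\,((v-v_*)\cdot\omega)_+\dd\omega\dd v_*,\qquad
\nu(g)=\iint g(v_*)\,((v-v_*)\cdot\omega)_+\dd\omega\dd v_* .
\]

The particle system consists of $N$ spheres of diameter $\eps=N^{-1/(d-1)}$ with states $Z_i=(X_i,V_i)$. Between collisions,
\begin{equation}\label{SDE}
\mathrm dX_i=V_i\dd t,\qquad \mathrm dV_i=\sigma_k(X_i,V_i)\circ\mathrm d\beta_k .
\end{equation}
When $X_j=X_i+\eps\omega$, the velocities $(V_i,V_j)=(v,v_*)$ are replaced by $(v',v_*')$. The empirical measure is $\mu^N_t=N^{-1}\sum_i\delta_{Z_i(t)}$.

\begin{hyp}[Noise]\label{hyp:noise}
We have $\Div_v\sigma_k=0$ and $\sum_k\|\sigma_k\|_{C_b^m}^2<\infty$ for every $m$. In addition, one of the following holds.
\begin{enumerate}
\item[(a)] For almost every $(x,v,v_*)$ there is a $k$ with $(\sigma_k(x,v)-\sigma_k(x,v_*))\wedge(v-v_*)\ne0$.
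\item[(b)] The $\sigma_k$ depend only on $x$, and for almost every $x$ there is a $k$ such that $D\sigma_k(x)$ is not a multiple of the identity.
\end{enumerate}
\end{hyp}

For fields depending only on $x$, condition (b) holds as soon as one of them is real analytic and not constant. Otherwise analyticity gives $D\sigma=\lambda(x)I$ everywhere, which forces $\lambda$ to be constant because $d\ge2$, and zero because $\sigma$ is bounded. An example is the single field $\sigma_1=(\alpha\sin2\pi x_1,0,\dots,0)$, with any $\alpha\ne0$.

\begin{hyp}[Initial data]\label{hyp:data}
The function $f_0$ is a probability density with $(|z|^2+|\log f_0|)f_0\in L^1(\X)$. The configuration $Z(0)$ is independent of the force, and has a density $F_N$ supported on non-overlapping configurations. In probability, $\mu_0^N\to f_0$ weakly and $\br{\mu^N_0,|z|^2}\to\br{f_0,|z|^2}$. For some $H_0\in\R$,
\[
\P\big(F_N(Z(0))\le e^{H_0N}\big)\to1 .
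\]
\end{hyp}

No factorization of $F_N$ is required. If $f_0$ is bounded by a Gaussian, one may take $f_0^{\otimes N}$ conditioned on the absence of overlaps, with any $H_0>\int f_0\log f_0$. Indeed the conditioning event has probability at least $(1-CN\eps^d)^N=e^{-o(N)}$, so exponentially unlikely events remain unlikely. Truncation and a diagonal argument then give admissible laws for every $f_0$, with the same range of $H_0$.

Let $\Phi_t$ be the stochastic flow of \eqref{SDE} for one particle. Put $f_t^\sharp=f_t\circ\Phi_t$ and $\cL=\frac12\sum_k(\sigma_k\cdot\nabla_v)^2$.

\begin{definition}\label{def:sol}
Let $f\ge0$ have continuous paths in $L^1(\X)$. It is a \emph{mild solution} if, almost surely, $\B^\pm(f,f)^\sharp(\cdot,z)\in L^1(0,T)$ for almost every $z$, and $f^\sharp_t=f_0+\int_0^t\B(f,f)^\sharp\dd s$ for all $t$.

It is a \emph{renormalized martingale solution} if the following hold.
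\begin{enumerate}
\item It is adapted to a filtration for which the $\beta_k$ are independent Brownian motions.
\item Almost surely, $(1+f)^{-1}\B^\pm(f,f)\in L^1_{\rm loc}([0,T]\times\X)$.
\item For all $\Gamma\in C^1(\R_+)$ with $(1+y)\Gamma'(y)$ bounded, and all $\varphi\in C_c^\infty(\X)$,
\begin{multline*}
\br{\Gamma(f_t),\varphi}=\br{\Gamma(f_0),\varphi}+\int_0^t\br{\Gamma(f),v\cdot\nabla_x\varphi+\cL\varphi}+\br{\Gamma'(f)\B(f,f),\varphi}\dd s\\
+\int_0^t\br{\Gamma(f),\sigma_k\cdot\nabla_v\varphi}\dd\beta_k .
\end{multline*}
\item All moments of $\sup_t\|(1+|z|^2+|\log f_t|)f_t\|_{L^1}$ are finite.
\end{enumerate}
\end{definition}

\begin{thm}\label{thm:main}
Assume Hypotheses \ref{hyp:noise} and \ref{hyp:data}. The particle system is almost surely well defined on $[0,T]$. The laws of $(\mu^N,\beta)$ are tight, where $\mu^N$ is regarded as a c\`adl\`ag path of probability measures. For every limit point $(f,\beta)$, the process $f$ is a mild solution and a renormalized martingale solution of \eqref{SB}.

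Moreover, almost surely $f$ satisfies $\partial_t\int f\dd v+\Div_x\int vf\dd v=0$, and for all $t$
\begin{gather}
\br{f_t,|v|^2}\le\br{f_0,|v|^2}+\int_0^t\br{f,\cL|v|^2}\dd s+2\int_0^t\br{f,v\cdot\sigma_k}\dd\beta_k,\label{energy}\\
\int f_t\log f_t\dd z\le H_0 .\label{entropy}
\end{gather}
\end{thm}

Subsequences are not needed while a regular solution exists.

\begin{cor}\label{cor}
In the setting of Theorem \ref{thm:main}, let $u$ be a mild solution starting from $f_0$, adapted to the filtration of $\beta$ and defined up to a stopping time $\tau\le T$. Suppose that almost surely
\[
\sup_{t\le\tau}\Big\|\int(1+|v|^3)u_t\dd v\Big\|_{L^1_x\cap L^\infty_x}<\infty .
\]
Then $\mu^N_t\to u_t$ weakly, uniformly on $[0,\tau]$, in probability.
\end{cor}

The roughness of the noise in time is not essential. Enumerate the open subintervals of $[0,T]$ with rational endpoints as $I_n$, and choose nonzero functions $0\le\psi_n\in C_c^\infty(I_n)$ with $\sum_n\|\psi_n\|_{C^n}<\infty$. Let $y_n$ be independent and uniform on $[-1,1]$. Then $a=\sum_ny_n\psi_n$ is a $C^\infty$ function, which can be made as small as we like.

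\begin{thm}\label{thm:smooth}
Let $\sigma(x)$ be a single field satisfying Hypothesis \ref{hyp:noise}(b), and assume Hypothesis \ref{hyp:data}. Replace \eqref{SDE} by $\ddot X_i=a(t)\sigma(X_i)$. Then the laws of $(\mu^N,a)$ are tight. For every limit point $(f,a)$, almost surely $f$ is a mild and renormalized solution of
\[
\partial_tf+v\cdot\nabla_xf+a(t)\sigma(x)\cdot\nabla_vf=\B(f,f),\qquad f|_{t=0}=f_0,
\]
and satisfies \eqref{entropy}.
\end{thm}

\begin{remark}
Some nondegeneracy of the force is necessary. If $\sigma$ is constant, a change of frame removes it, and the conclusion fails under Hypothesis \ref{hyp:data}. To see this, run the unforced gas on the torus for a short time from non-Maxwellian data, and reverse all velocities. By the theorems of Liouville and Lanford, the resulting laws satisfy Hypothesis \ref{hyp:data}, and their limit solves the equation with $-\B$ in place of $\B$. Thus, among analytic fields $\sigma(x)$ that are bounded with all their derivatives, Theorem \ref{thm:main} holds exactly for the non-constant ones.
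\end{remark}

\begin{remark}
The definition of solution in \cite{PS} also contains a bound on the entropy dissipation. We do not prove that bound for our limits, and it is not part of Definition \ref{def:sol}. We also obtain no rate of convergence.
\end{remark}

\subsection{Outline of the deterministic theory}

The known derivations compare the particle system with a given solution by expanding both in collision histories. The convergence of these expansions depends on pointwise control of the solution. The method of \cite{DL} needs only bounds on mass, energy and entropy. It obtains a limit by weak compactness and identifies the collision operator by velocity averaging. The possibility of an approach of this type for hard spheres is discussed in \cite{BGSS2}.

There are two obstacles. First, the entropy bound is invariant under time reversal, so it cannot imply the Stosszahlansatz: a configuration can have the wrong collision statistics at an entropy cost of order $N$. Second, the a priori bounds do not control the number of collisions. A small part of the gas may collide at an arbitrarily high rate, and might spoil the statistics of the rest.

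\subsection{Overview of the article}

Section \ref{sec:prelim} isolates the one property of the force that is used: given the past, two prescribed point particles almost surely do not meet.

Section \ref{sec:iso} removes the second obstacle, for each fixed realization of the force. We look only at the first collision of each particle after a given time, and at its last collision before a given time. There are at most $N$ of each. An exponential estimate shows that almost all of them are well separated in time from the other collisions of both partners.

Section \ref{sec:free} removes the first obstacle. Freeze the configuration and draw $n$ independent continuations of the force. Each continuation selects about $N$ pairs whose free paths come into contact, and different continuations select different pairs. The union is a graph with mean degree of order $n$. We show that on such a graph, up to an error of order $n^{-1/2}$, the edge statistics are determined by the macroscopic density. The continuations are exchangeable, so the same is true of the actual one.

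Section \ref{sec:ident} combines these results and shows that the separated collisions have the limiting intensity $ff_*((v-v_*)\cdot\omega)_+$. Section \ref{sec:proof} deduces the equation. Two auxiliary lemmas are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

\subsection{Kinetic flows}

A \emph{kinetic flow} is a family $\Phi_t=(X_t,V_t)$, $t\in[0,T]$, of volume preserving $C^1$ diffeomorphisms of $\X$ such that $\Phi_0=\mathrm{id}$, $\partial_tX_t=V_t$, and $\Phi_t(z)$, $\Phi_t^{-1}(z)$, $D\Phi_t(z)$ are continuous in $(t,z)$. Flows are given the topology of locally uniform convergence of these three maps. We write $\Phi_{s,t}=(X_{s,t},V_{s,t})=\Phi_t\circ\Phi_s^{-1}$. The curve $t\mapsto\Phi_t(z)$ is the \emph{free path} with \emph{label} $z$.

Let $\cC=[0,T]\times\Lambda\times\R^{2d}\times\mathbb S^{d-1}$, with points $c=(t,x,v,v_*,\omega)$ and measure
\[
\mathrm dc=((v-v_*)\cdot\omega)_+\dd t\dd x\dd v\dd v_*\dd\omega .
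\]
An ordered pair of free paths has the \emph{contact} $c$ if at time $t$ their states are $(x,v)$ and $(x+\eps\omega,v_*)$, and the normal speed $(v-v_*)\cdot\omega$ is positive. Free paths pass through one another. To $c$ we attach the labels
\[
z(c)=\Phi_t^{-1}(x,v),\qquad z_*(c)=\Phi_t^{-1}(x,v_*),\qquad z'(c)=\Phi_t^{-1}(x,v').
\]

\begin{lem}\label{lem:geom}
Let $\Phi$ be a kinetic flow, $R\ge1$ and $\eps<1/8$.
\begin{enumerate}
\item[(i)] For Borel $G\ge0$ on $\cC$, summing over the contacts of the free paths with labels $z,z_*$,
\[
\iint\sum_cG(c)\dd z\dd z_*=\eps^{d-1}\int G\dd c .
\]
\item[(ii)] Let $\gamma$ be a Lipschitz curve in $\Lambda$ defined on an interval $I$. The set of labels whose free path has speed at most $R$ on $I$, and is at distance $\eps$ from $\gamma(t)$ for some $t\in I$, has measure at most $C_R\,\eps^{d-1}\int_I(1+|\dot\gamma|)\dd t$.
\item[(iii)] For each $\kappa>0$ there is $h>0$, independent of $\eps$, with the following property. Suppose two free paths are at distance $\eps$ at time $t$, with states in $\{|z|\le R\}$ and normal speed at least $\kappa$ in absolute value. Then their distance exceeds $\eps$ on $[t-h,t)$ if they are approaching, and on $(t,t+h]$ if they are separating.
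\end{enumerate}
\end{lem}

\begin{proof}
For (iii), the function $(X_*-X)\cdot\omega$ has derivative $(V_*-V)\cdot\omega$, which keeps its sign near $t$ by uniform continuity.

For (ii), cut $I$ into intervals $I'$ with $\ell=\int_{I'}(R+|\dot\gamma|)\le\eps$. If the distance equals $\eps$ at some time in $I'$, then at the left endpoint of $I'$ it lies in $[\eps-\ell,\eps+\ell]$. The corresponding states have measure at most $C_R\eps^{d-1}\ell$, and the flow preserves volume.

For (i) it suffices to treat continuous $G$ with compact support in $\{0<t<T,\ (v-v_*)\cdot\omega>0\}$. Write $X_*-X=\rho\,\omega$ along the two paths, with $\rho$ the distance. Then
\[
\sum_cG(c)=\lim_{\delta\to0}\frac1\delta\int_0^TG(t,X,V,V_*,\omega)\,|\dot\rho|\,\1_{\eps<\rho<\eps+\delta}\dd t .
\]
The convergence is bounded, because $\rho$ is monotone on an interval of fixed length around each time at which the integrand is nonzero. Integrate in $(z,z_*)$, use Fubini's theorem, and change variables by $\Phi_t$.
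\end{proof}

The next lemma extends Alexander's theorem \cite{Al} to kinetic flows. It is proved in Appendix \ref{app:flow}.

\begin{lem}\label{lem:liouville}
Let finitely many hard spheres follow a kinetic flow between collisions. For almost every configuration at time $s$, the motion is defined until $T$ or until $\sum_i|Z_i|^2$ becomes unbounded. Its collisions are binary, non-grazing, locally finite in number, and occur at distinct times. The map from time $s$ to time $t$ is injective and measure preserving on its domain.
\end{lem}

\subsection{Random kinetic flows}

Conditioning $Z(0)$ on an event of probability $1-o(1)$ does not affect the limit points. We therefore assume from now on that
\[
F_N\le2e^{H_0N},\qquad\br{\mu_0^N,|z|^2}\le C .
\]
Put $\En=\sup_{t\le T}\br{\mu^N_t,|z|^2}$. Sections \ref{sec:iso}--\ref{sec:ident} and Section \ref{sec:mild} use only the following properties of the force.

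\begin{hyp}\label{hyp:flow}
The random kinetic flow $\Phi$ is adapted to a filtration $(\cE_t)$, and $Z(0)$ is independent of $\cE_T$.
\begin{enumerate}
\item[(F1)] The motion is almost surely defined on $[0,T]$, and $\sup_N\E\,\En<\infty$.
\item[(F2)] There is an open set $\cN\subset\Lambda\times\R^{2d}$ of full measure with the following property. For each $r$, almost surely, the conditional law of $\Phi$ given $\cE_r$ assigns probability zero, for every pair of labels $(z,z_*)$, to the event
\[
\exists\,t\in(r,T):\quad X_t(z)=X_t(z_*),\quad(X_t(z),V_t(z),V_t(z_*))\in\cN .
\]
\end{enumerate}
\end{hyp}

We call the event in (F2) a \emph{meeting} after $r$.

\begin{prop}
The flows in Theorems \ref{thm:main} and \ref{thm:smooth} satisfy Hypothesis \ref{hyp:flow}, and all moments of $\En$ are bounded uniformly in $N$.
\end{prop}

\begin{proof}
The solution of \eqref{SDE} is a kinetic flow by \cite[Theorems 4.6.5 and 4.3.2]{Ku}. We let $(\cE_t)$ be the filtration of $\beta$. The quantity $\br{\mu^N_t,|z|^2}$ does not jump at collisions. By It\^o's formula, its drift and the rate of its quadratic variation are at most $C(1+\br{\mu_t^N,|z|^2})$. Stopping, the Burkholder--Davis--Gundy inequality and Gr\"onwall's lemma exclude explosion and bound the moments. For the smooth force Gr\"onwall's lemma suffices.

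Write $w=v-v_*$. In case (a) put $p=0$ and $\theta_k=w\wedge(\sigma_k(x,v)-\sigma_k(x,v_*))$. In case (b) put $p=1$ and $\theta_k=w\wedge D\sigma_k(x)w$. Let $\cN$ be the open set where some $\theta_k\ne0$. It has full measure; in case (b) this is because $w\wedge Aw$ is a nonzero polynomial in $w$ unless $A$ is a multiple of the identity.

\emph{The Brownian force.} By the Markov property we may take $r=0$. Let $Y=X-X_*$ and $W=V-V_*$ along the two paths. Fix a compact $\cK\subset\cN$ and let $A=2/\min_\cK|w|$. Let $\pi(\rho)$ be the supremum, over initial states with $(x,v,v_*)\in\cK$ and $|Y_0|=\rho$, of the probability that $Y$ vanishes in $[0,A\rho]$. We claim that $\pi(\rho)\to0$ as $\rho\to0$.

Take a sequence of initial states along which $\rho\to0$, $(x,v,v_*)$ converges, and $Y_0/\rho\to e$. Then $Y_{\rho u}/\rho\to e+uw$ uniformly for $u\in[0,A]$, in probability. The claim is clear unless $e=-u_0w$ with $u_0=1/|w|$. In that case a zero of $Y$ can only occur at $u=u_0+o(1)$, apart from an event of vanishing probability. Consider $L=Y\wedge W$, which vanishes whenever $Y$ does. It satisfies $\mathrm dL=Y\wedge\mathrm dW$. The It\^o drift of $W$ is bounded in case (a) and zero in case (b). By Brownian scaling,
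\[
\rho^{-p-3/2}(L_{\rho u}-L_0)\ \longrightarrow\ G_u=\sum_k\theta_k\int_0^u(u'-u_0)^{p+1}\dd\tilde\beta_k(u')
\]
in law in $C[0,A]$, where the $\tilde\beta_k$ are independent Brownian motions. Pass to a subsequence on which the deterministic quantity $-\rho^{-p-3/2}L_0$ has a limit $l$, possibly infinite. The upper limit of the probabilities in question is at most $\P(G_{u_0}=l)$. This is zero, since $G_{u_0}$ is a Gaussian vector with nonzero covariance. The claim follows.

Now suppose that the paths meet at time $t$. Since $w\ne0$ on $\cN$, there is a rational $r_0<t$ with $Y\ne0$ on $[r_0,t)$. The meeting point is interior to some set $\cK$ in a fixed countable exhaustion of $\cN$. For all small $\rho$, at the first time after $r_0$ at which $|Y|=\rho$, the state is in $\cK$, and $Y$ vanishes within a further time $A\rho$. By the strong Markov property and Fatou's lemma, for given $r_0$ and $\cK$ this event has probability at most $\liminf_{\rho\to0}\pi(\rho)=0$.

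\emph{The smooth force.} Let $\cE_r$ be generated by the $y_n$ with $I_n\cap[0,r]\ne\emptyset$. Suppose the paths meet at time $t>r$, and take $I_n\subset(t-\delta,t)$ with $\delta<t-r$. Since $\partial_vX_{u,t}=(t-u)I+O((t-u)^3)$,
\begin{align*}
\partial_{y_n}Y_t&=\int\psi_n(u)(t-u)\big[\sigma(X_u)-\sigma(X_{*,u})+O((t-u)^2)\big]\dd u\\
&=-\big(D\sigma(x)w+O(\delta)\big)\int\psi_n(u)(t-u)^2\dd u .
\end{align*}
For small $\delta$ this vector is linearly independent of $\partial_tY_t=w$. Hence $(t,y_n)$ is an isolated zero of $Y$, regarded as a function of these two variables. With $n$ and the other coefficients fixed, only countably many values of $y_n$ belong to isolated zeros. As $y_n$ has a density and is independent of $\cE_r$, (F2) follows.
\end{proof}

\subsection{A priori bounds}

By Lemma \ref{lem:liouville}, the conditional law of $Z(s)$ given $\cE_T$ depends only on $\cE_s$, and has a density $F_N^s\le2e^{H_0N}$. Consequently
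\begin{equation}\label{dom}
F_N^s\le e^{C_AN}M^{\otimes N}\quad\text{on }\Big\{\sum_i|z_i|^2\le AN\Big\},\qquad
\E\int F^s_N\log\frac{F_N^s}{M^{\otimes N}}\le CN .
\end{equation}

\section{Isolation of Collisions}\label{sec:iso}

A collision at time $t$ is \emph{$h$-isolated} if $h\le t\le T-h$ and neither partner has another collision in $[t-h,t+h]$. Random variables $\xi_{N,h}\ge0$ are \emph{negligible} if, for every $\delta>0$,
\[
\lim_{h\to0}\limsup_{N\to\infty}\P(\xi_{N,h}>\delta N)=0 .
\]

Fix a time $s$. For a set $I$ of particles, let $\theta_I$ be the first time after $s$ at which a member of $I$ collides with a particle outside $I$, with $\theta_I=\infty$ if there is none. For a pair $I$, let $r_I$ be the first time in $(s,T]$ at which the free paths issued from its states at time $s$ are at distance $\eps$. The pair is \emph{$h$-critical} relative to $s$ if $r_I$ exists and at least one of the following holds:
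\begin{itemize}
\item $|\theta_I-r_I|\le h$;
\item the pair, evolved in the absence of the other particles, collides again in $(r_I,r_I+h]$.
\end{itemize}
In the second case we say that the pair \emph{rebounds}.

\begin{prop}\label{prop:iso}
For each fixed $s$, the following quantities are negligible.
\begin{enumerate}
\item[(a)] The maximum, over time intervals of length $h$, of the number of particles that collide in the interval.
\item[(b)] The maximal number of disjoint $h$-critical pairs relative to $s$.
\item[(c)] The number of particles whose first collision after $s$ is not $h$-isolated, and the number whose last collision before $s$ is not $h$-isolated.
\end{enumerate}
\end{prop}

\subsection{An exponential estimate for first encounters}

Fix the flow and $R_0\ge1$. Constants in this subsection depend on them, but not on $N$, $h$ or $s$. Call particle $i$ \emph{slow} if $|Z_i(s)|\le R_0$. Give each particle $j$ a mark $m_j(t)\in\{0,1\}$, piecewise constant in $t$ and determined by $t$ and the collision times of $j$ in $(s,t)$.

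Let $p\in\{1,2\}$. A set $I$ of $p$ slow particles is \emph{marked} if $\theta_I\le T$ and the outside particle $j$ met at that time has $m_j(\theta_I)=1$. For $p=2$ we require in addition that $|\theta_I-r_I|\le h$ and that $I$ does not rebound.

\begin{lem}\label{lem:first}
There is a constant $C$ such that, with
\[
B=\frac{Ch^{p-1}}N\sum_{j=1}^N\int_s^Tm_j(t)(1+|V_j(t)|)\dd t,
\]
the following holds for all $b>0$ and $k\ge1$. The set of configurations at time $s$ for which the motion is defined on $[s,T]$, $B\le b$, and there are $2k$ disjoint marked sets, has $M^{\otimes N}$-measure at most $(ebN/k)^k$.
\end{lem}

The proof integrates out one encounter at a time, in the spirit of the cluster estimates in \cite{BGSS}.

\begin{proof}
\emph{Step 1.} Let $\gamma$ be a Lipschitz curve on an interval $U$. Consider the data of $p$ slow particles such that, evolved alone, one of them is at distance $\eps$ from $\gamma(t)$ at some $t\in U$. For $p=2$ require also $|t-r_I|\le h$ and no rebound. We claim that these data have measure at most
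\begin{equation}\label{one}
Ch^{p-1}N^{-p}\int_U(1+|\dot\gamma|)\dd t .
\end{equation}
For $p=1$ this is Lemma \ref{lem:geom}(ii).

For $p=2$ the pair has just one collision up to time $r_I+h$. Hence its speeds, and those of the free paths through its states, are bounded by a constant $R$. Cut $U$ into intervals $U'$ of length at most $h$, as in the proof of Lemma \ref{lem:geom}(ii), and suppose $t\in U'$. At the left endpoint $t_0$ of $U'$, the state of one member lies in a set of measure $C\eps^{d-1}\int_{U'}(1+|\dot\gamma|)$. The free paths through the two states at time $t_0$ are at distance $\eps$ at the time $r_I\in[t_0-2h,t_0+2h]$. Given the first state, Lemma \ref{lem:geom}(ii) therefore confines the second to a set of measure $Ch\eps^{d-1}$. The motion of the pair preserves measure, and \eqref{one} follows.

\emph{Step 2.} At most two of the $2k$ sets share a value of $\theta$. We can thus choose $k$ of them with $\theta_1<\dots<\theta_k$, where $\theta_l=\theta_{I_l}$. There are at most $N^{pk}$ choices of $(I_1,\dots,I_k)$; fix one. Let $J_l$ be the complement of $I_l\cup\dots\cup I_k$, so that $J_{l+1}=J_l\cup I_l$.

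Up to time $\theta_l$, the systems $J_l$ and $I_l$ each move as if they were alone, and $\theta_l$ is the first time at which they touch. We use this as a definition of $\theta_l$ as a function of the data of $J_{l+1}$ only. Put $\theta_0=s$. Let $A_l$ be the event that $\theta_l$ is defined, exceeds $\theta_{l-1}$, and is an encounter of the kind required for $I_l$ to be marked. This event depends only on the data of $J_{l+1}$. Using the motion of $J_l$ alone, set
\[
u_l=Ch^{p-1}N^{-p}\sum_{j\in J_l}\int_{\theta_{l-1}}^{\theta_l}m_j(t)(1+|V_j(t)|)\dd t .
\]

Fix the data of $J_l$. Then $u_l$ is a continuous nondecreasing function of $\theta_l$. Applying \eqref{one} to the marked parts of the trajectories of $J_l$, we see that the data of $I_l$ for which $A_l$ holds and $u_l\le u$ have $M^{\otimes p}$-measure at most $u$. Hence, for $\lambda>0$,
\[
\int\1_{A_l}e^{-\lambda u_l}\dd M^{\otimes p}\le\int_0^\infty\lambda e^{-\lambda u}u\dd u=\frac1\lambda .
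\]
On the set to be estimated, all the $A_l$ hold and $\sum_lu_l\le bN^{1-p}$. Integrating over $I_k,I_{k-1},\dots,I_1$ in this order bounds its measure by $\exp(\lambda bN^{1-p})\lambda^{-k}$. Choose $\lambda=kN^{p-1}/b$ and multiply by $N^{pk}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:iso}}

Fix $A$ and $\delta$, condition on $\cE_T$, and work on $\{\En\le A\}$. With $R_0^2=1+A/\delta$, all but $\delta N$ particles are slow. Take $k=\lceil\delta N\rceil$, and choose $b$ so small that $e^{C_A}(eb/\delta)^\delta\le1/2$. By \eqref{dom} and Lemma \ref{lem:first},
\begin{equation}\label{exp}
\P\big(\En\le A,\ B\le b,\ \text{there are $2k$ disjoint marked sets}\ \big|\ \cE_T\big)\le2^{-N}.
\end{equation}
By (F1) and Fatou's lemma, a quantity is negligible if, for almost every flow, all $A,\delta$, and all sufficiently small $h$, the conditional probability that $\En\le A$ and the quantity exceeds $10\delta N$ tends to zero.

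\emph{Proof of (a).} Take $p=1$ and $m_j=\1_{[s,s+h]}$. Then $B\le Ch(1+\sqrt A)\le b$ for small $h$. Apply \eqref{exp} at each multiple $s$ of $h$. Every interval of length $h$ is covered by two of the resulting intervals.

\emph{Proof of (b).} Take $p=2$ and $m_j=1$. Then $B\le ChT(1+\sqrt A)$, and \eqref{exp} controls the slow critical pairs that do not rebound. Given $\kappa>0$, Lemma \ref{lem:geom}(iii) shows that for small $h$ a slow pair can rebound only if its first contact has normal speed less than $\kappa$. By Lemma \ref{lem:geom}(i) such pairs have measure at most $C\kappa/N$. The $M^{\otimes N}$-probability of finding $k$ disjoint ones is at most $(C\kappa N)^k/k!\le(eC\kappa/\delta)^k$. Choose $\kappa$ small and use \eqref{dom}.

\emph{Proof of (c).} Take $p=1$, and let $m_j(t)=1$ if $j$ has a collision in $(s,t)\cap[t-h,t)$. Let $n_h$ be the quantity in (a). By the Cauchy--Schwarz inequality,
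\[
B\le CT(1+\sqrt A)(n_h/N)^{1/2}.
\]
By \eqref{exp} and the proof of (a), the number of particles whose first partner after $s$ has collided, after $s$, within the preceding time $h$ is negligible.

Fix a small value $h_1$ of this parameter, discard those particles, and put $s_l=s+lh_1$. If a remaining first collision occurs at $t\in(s_l,s_{l+1}]$, it is the first collision after $s_l$ for both partners. For each $l$ these collisions form disjoint pairs. Such a collision is $h$-isolated unless $t\le s_l+h$, or $t\ge T-h$, or the pair is $h$-critical relative to $s_l$. There are finitely many $l$, so (a) and (b) show that the exceptions are negligible as $h\to0$. Now let $h_1\to0$.

The whole argument uses only the bound on $F^s_N$ and the bound on $\En$, for a fixed flow. Reversing time and velocities preserves these bounds and turns a kinetic flow into a kinetic flow. This gives the statement about last collisions.\qed

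\section{The Stosszahlansatz for Free Paths}\label{sec:free}

We now count the contacts of the free paths issued from the true configuration at a given time. Enlarge the probability space by auxiliary random variables independent of $(Z(0),\cE_T)$. Let $\cF_t$ be generated by these variables, $Z(0)$ and $\cE_t$.

\subsection{Comparison with an independent sample}

Most of the configuration can be placed inside a larger independent sample. The construction is von Neumann's rejection method. A coupling of this kind is used in \cite{HRS}.

\begin{lem}\label{lem:sample}
For each $s$ and each integer $K\ge3$ there are $\cF_s$-measurable points $\xi_1,\dots,\xi_{K^2N}$ and an $\cF_s$-measurable set of particles $\cG_{s,K}$ with these properties.
\begin{enumerate}
\item The $\xi_\alpha$ are independent with law $M$, and independent of $\cE_T$.
\item The states $Z_i(s)$, $i\in\cG_{s,K}$, are distinct members of the sample $(\xi_\alpha)$.
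\item The expected number of particles outside $\cG_{s,K}$ is at most $CN/\log K$.
\end{enumerate}
\end{lem}

\begin{proof}
Condition on $\cE_T$; the construction will depend only on $\cE_s$. Let $\rho_i$ be the density with respect to $M$ of $Z_i(s)$ given $Z_1(s),\dots,Z_{i-1}(s)$. Keep $Z_i(s)$ with probability $\min(1,(K-1)/\rho_i(Z_i(s)))$, and otherwise replace it by an independent point of law $M$. The resulting point has conditional density
\[
\tilde\rho_i=\min(\rho_i,K-1)+\int(\rho_i-K+1)_+\dd M\le K .
\]
Place it at position $G_i$ of a sequence, where $G_i$ is an independent geometric variable with parameter $1/K$. Fill the earlier positions independently with density $(K-\tilde\rho_i)/(K-1)$, and the later ones with law $M$.

This is the law of an independent $M$-distributed sequence in which each term is accepted with probability $\tilde\rho_i/K$, and $G_i$ is the first accepted position. So the sequence is independent with law $M$, conditionally on $Z_1(s),\dots,Z_{i-1}(s)$ and on the sequences already constructed. Its first $K^2$ terms form the $i$-th block of the sample.

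Put $i\in\cG_{s,K}$ if $Z_i(s)$ was kept and $G_i\le K^2$. By the chain rule for entropy and \eqref{dom}, the expected number of failures is at most
\[
Ne^{-K}+\frac1{\log(K-1)}\sum_i\E\int\rho_i\log^+\rho_i\dd M\le\frac{CN}{\log K}.\qedhere
\]
\end{proof}

Let $\cK\subset\cC$ be a compact set on which the normal speed is positive. For $i\in\cG_{s,K}$, let $d_i$ be the number of contacts in $\cK$, in either order, between the free path issued from $Z_i(s)$ and those issued from the other members of $\cG_{s,K}$. By Lemma \ref{lem:geom}(iii), two paths have a bounded number of contacts in $\cK$. By Lemma \ref{lem:geom}(ii), a sample point has such a contact with a given path with probability at most $C/N$. Therefore
\begin{equation}\label{degree}
\E\Big[\sum_{i\in\cG_{s,K}}d_i^2\ \Big|\ \cE_T\Big]\le C(\Phi,K,\cK)\,N .
\end{equation}

\subsection{Velocity averaging}

For $\varphi\in C_c(\cC)$, a shift $y:\mathbb S^{d-1}\to\R^d$, and bounded functions $g,\tilde g$ of the label, let
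\[
T_y(g,\tilde g)=\int\varphi(c)\,g(\Phi_t^{-1}(x,v))\,\tilde g(\Phi_t^{-1}(x+y(\omega),v_*))\dd c .
\]
We need the following pathwise form of the averaging lemma of \cite{GLPS}.

\begin{lem}\label{lem:avg}
For every kinetic flow, $\sup_{|g|,|\tilde g|\le1}|T_y(g,\tilde g)-T_0(g,\tilde g)|\to0$ as $\|y\|_\infty\to0$.
\end{lem}

\begin{proof}
Approximate $\varphi\,((v-v_*)\cdot\omega)_+$ by sums of products of a function of $v_*$ and a function of the other variables. Translations act uniformly continuously on compact subsets of $L^2$. It therefore suffices to show that, for $\psi\in C_c([0,T]\times\X)$, the operator
\[
(Ag)(t,x)=(A_tg)(x)=\int\psi(t,x,v)\,g(\Phi_t^{-1}(x,v))\dd v
\]
is compact from $L^2(\X)$ to $L^2([0,T]\times\Lambda)$. By a partition of unity we may assume that $\psi$ is supported in a small ball.

The $A_t$ are uniformly bounded, and $AA^*$ has the operator-valued kernel $A_tA_{t'}^*$. The part with $|t-t'|\le\delta$ has norm $O(\delta)$. For the rest,
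\[
(A_tA_{t'}^*u)(x)=\int\psi(t,x,v)\,\psi(t',\Phi_{t,t'}(x,v))\,u(X_{t,t'}(x,v))\dd v .
\]
On the small ball, $\partial_vX_{t,t'}=\int_t^{t'}\partial_vV_{t,r}\dd r$ differs from $(t'-t)I$ by at most $|t'-t|/2$. Thus $v\mapsto X_{t,t'}(x,v)$ is injective there, with Jacobian at least $(\delta/2)^d$ in absolute value. This part of $AA^*$ has a bounded, compactly supported kernel, and so is Hilbert--Schmidt. Hence $AA^*$ is compact, and so is $A$.
\end{proof}

\subsection{The main proposition}

Let $s\le r<T$, and let $S,\tilde S\subset\cG_{s,K}$ be $\cF_r$-measurable sets. Let $g^N=N^{-1}\sum_{i\in S}\delta_{\Phi_s^{-1}Z_i(s)}$, and define $\tilde g^N$ from $\tilde S$ in the same way. On $\cC_r=\cC\cap\{r<t<T\}$ define
\[
\Pi^N=\frac1N\sum_{i\in S,\ j\in\tilde S,\ i\ne j}\ \sum_c\delta_c,
\]
where $c$ runs over the contacts of the free paths issued from $Z_i(s)$ and $Z_j(s)$ at time $s$.

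\begin{prop}\label{prop:free}
The measures $\Pi^N$ are tight for the vague topology on $\cC_r$. If $(\Phi,g,\tilde g,\Pi)$ is a limit point in law of $(\Phi,g^N,\tilde g^N,\Pi^N)$, then $g$ and $\tilde g$ have densities bounded by $K^2$, and
\[
\Pi=g(z(c))\,\tilde g(z_*(c))\dd c\quad\text{on }\cC_r .
\]
\end{prop}

For a kernel $U$ on $\X^2$, let $\|U\|_2$ be its norm in $L^2(M\otimes M)$. Let $\|U\|_*$ be the supremum over $z$ of $\int(|U(z,\cdot)|+|U(\cdot,z)|)\dd M$. For a sample $\xi=(\xi_1,\dots,\xi_m)$, put
\[
\|U\|_\square=\sup_{|g|,|\tilde g|\le1}\iint U\,g\otimes\tilde g\dd M\dd M,\qquad
\|U\|_\xi=\max_{a,\tilde a\in[-1,1]^m}\frac1{m^2}\sum_{\alpha\ne\alpha'}a_\alpha\tilde a_{\alpha'}U(\xi_\alpha,\xi_{\alpha'}).
\]
The next lemma is a version of the estimate of Rudelson and Vershynin \cite{RV} for the cut norm of a random submatrix. It is proved in Appendix \ref{app:cut}.

\begin{lem}\label{lem:cut}
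If $\xi_1,\dots,\xi_m$ are independent with law $M$, then
\[
\E\|U\|_\xi\le\|U\|_\square+Cm^{-1/2}\|U\|_2,\qquad
\operatorname{Var}\|U\|_\xi\le C\big(m^{-1}\|U\|_*^2+m^{-2}\|U\|_2^2\big).
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:free}]
The bound on $g,\tilde g$ follows from Lemma \ref{lem:sample} and the law of large numbers. Lemma \ref{lem:geom}(i) gives $\E\,\Pi^N\le K^4\dd c$. So $\Pi^N$ is tight, and $\Pi$ almost surely does not charge any given $\mathrm dc$-null set. It is therefore enough to identify $\br{\Pi,\varphi}$ for continuous $\varphi$ with compact support in
\[
\{r<t<T,\ (v-v_*)\cdot\omega>0,\ (x,v,v_*)\in\cN\}.
\]

\emph{Step 1: kernels.} For states $z,z_*$ at time $s$, write $(X,V)=\Phi_{s,t}z$ and $(X_*,V_*)=\Phi_{s,t}z_*$. With a standard mollifier $\chi_\eta$, set
\[
W_\eps(z,z_*)=N\sum_c\varphi(c),\qquad
W^\eta(z,z_*)=\iint\varphi(t,X,V,V_*,\omega)\,((V-V_*)\cdot\omega)_+\,\chi_\eta(X_*-X)\dd\omega\dd t .
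\]
Let $U=W_\eps-W^\eta$ and
\[
\Delta_N(\Phi)=\frac1{N^2}\sum_{i\in S,\ j\in\tilde S,\ i\ne j}U(Z_i(s),Z_j(s)).
\]
The contribution of $W_\eps$ to $\Delta_N$ is $\br{\Pi^N,\varphi}$. Our aim is to prove
\begin{equation}\label{aim}
\lim_{\eta\to0}\limsup_{N\to\infty}\E\min(1,|\Delta_N|)=0 .
\end{equation}

For a fixed flow, $W^\eta$ is continuous and compactly supported. Lemma \ref{lem:geom}(ii) and (iii) give $|W_\eps|\le CN$ and $\|W_\eps\|_*\le C$, so $\|W_\eps\|_2^2\le CN$. By Lemma \ref{lem:geom}(i), the bilinear form of $W_\eps$, written in labels, is $T_y$ with $y=\eps\omega$. That of $W^\eta$ is an average of the forms $T_y$ with $|y|\le\eta$. Hence Lemma \ref{lem:avg} gives $\lim_\eta\limsup_N\|U\|_\square=0$. Given $\delta>0$, the set of flows
\[
\mathcal O=\big\{\limsup_NN^{-1}\|W_\eps\|_2^2\le A,\ \ \limsup_N\|U\|_\square\le\delta\big\}
\]
thus has probability at least $1-\delta$ when $A$ is large and $\eta$ is small.

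\emph{Step 2: independent continuations are orthogonal.} Let $\Phi^1,\dots,\Phi^n$ be conditionally independent copies of $\Phi$ given $\cF_r$. They agree with $\Phi$ on $[0,r]$, and their conditional law depends only on $\cE_r$. Denote their kernels by $W_\eps^l$ and $U^l$. We claim that almost surely
\begin{equation}\label{orth}
\frac1N\iint|W^1_\eps W_\eps^2|\dd M\dd M\to0 .
\end{equation}

Let $P_\eps(c)$ be the pair of states at time $s$ whose $\Phi^1$-paths have the contact $c$. By Lemma \ref{lem:geom}(i) and the bound $|W^2_\eps|\le CN$, the left side of \eqref{orth} is at most
\[
C\int|\varphi(c)|\,\1\{W^2_\eps(P_\eps(c))\ne0\}\dd c .
\]
As $\eps\to0$, $P_\eps(c)$ converges to a pair $P_0(c)$. Suppose the indicator is nonzero along a sequence $\eps\to0$. Since the support of $\varphi$ is compact, the $\Phi^2$-paths issued from $P_0(c)$ then have a meeting after $r$. Given $\cE_r$, $\Phi^1$ and $c$, this has probability zero by (F2). Fubini's theorem and dominated convergence give \eqref{orth}.

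\emph{Step 3: averaging over the continuations.} For $\varsigma\in\{-1,1\}^n$ let
\[
U_\varsigma=\frac1n\sum_{l=1}^n\varsigma_l\1_{\mathcal O}(\Phi^l)\,U^l .
\]
By Steps 1 and 2, almost surely $\|U_\varsigma\|_*$ is bounded in $N$, and
\[
\limsup_N\|U_\varsigma\|_\square\le\delta,\qquad\limsup_NN^{-1}\|U_\varsigma\|_2^2\le A/n .
\]
The sets $S,\tilde S$ and the states $Z_i(s)$ are $\cF_r$-measurable, so they are the same for all $n$ continuations. The states of $S$ and $\tilde S$ lie in the sample $\xi$ of Lemma \ref{lem:sample}, which has size $m=K^2N$. Choosing $\varsigma_l$ to be the sign of $\Delta_N(\Phi^l)$, we obtain
\[
\frac1n\sum_{l=1}^n\1_{\mathcal O}(\Phi^l)\,|\Delta_N(\Phi^l)|\le K^4\max_\varsigma\|U_\varsigma\|_\xi .
\]
Given $\Phi^1,\dots,\Phi^n$, the sample is still independent with law $M$. By Lemma \ref{lem:cut}, the $2^n$ variables on the right have conditional variances tending to zero. The upper limit of the conditional expectation of their maximum is therefore at most $\delta+C\sqrt{A/n}$.

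Each pair $(\Phi^l,\Delta_N(\Phi^l))$ has the law of $(\Phi,\Delta_N(\Phi))$. By concavity of $\min(1,\cdot)$ and Fatou's lemma,
\[
\limsup_N\E\min(1,|\Delta_N|)\le\delta+K^4\big(\delta+C\sqrt{A/n}\big).
\]
Let $n\to\infty$, then $\eta\to0$, and finally $\delta\to0$. This proves \eqref{aim}.

\emph{Step 4: the limit.} Up to a diagonal term of order $1/N$, the contribution of $W^\eta$ to $\Delta_N$ is a continuous function of $(\Phi,g^N,\tilde g^N)$. Its limit is $\int\chi_\eta(y)T_y(g,\tilde g)\dd y$, which tends to $T_0(g,\tilde g)$ as $\eta\to0$. By \eqref{aim}, $\br{\Pi,\varphi}=T_0(g,\tilde g)$ almost surely.
\end{proof}

\section{Compactness and Identification of the Collision Measure}\label{sec:ident}

\subsection{Compactness}

The label $\zeta_i(t)=\Phi_t^{-1}Z_i(t)$ of a particle changes only at its collisions. For $s\le t$ let
\[
g^N_{s,t}=\frac1N\sum_{i\text{ has no collision in }(s,t]}\delta_{\zeta_i(s)} .
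\]
Thus $\mu_t^N$ is the image of $g^N_{t,t}$ under $\Phi_t$. Each collision of particles $i,j$ defines two points of $\cC$, one for each order. Let $q_h^N$ be $N^{-1}$ times the sum of the Dirac masses at the ordered $h$-isolated collisions. Let $q^N_{h,s}\le q_h^N$ be the part coming from those that are the first collision after $s$ of the first particle in the pair.

By Proposition \ref{prop:iso}(a), the paths $t\mapsto g^N_{t,t}$ are asymptotically equicontinuous in total variation, in probability. Together with (F1), this makes them tight, with limits that are continuous in total variation. Hence $\mu^N$ is tight.

The measures $q^N_h$ are tight for weak convergence, for each fixed $h$. Indeed, in an interval $[lh,(l+1)h]$ each particle has at most one $h$-isolated collision, and it moves freely from time $lh$ until that collision. So the mass is bounded, and (F1) controls the mass outside compact sets.

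Let $\cD$ be the set of rational multiples of $T$ in $[0,T]$. From now on the parameters $s,r,t,h$ are taken in $\cD$. Given any subsequence, extract a further one along which the force, the flow, the path $g^N_{t,t}$, the measures $g_{s,t}^N,q^N_h,q^N_{h,s}$, and the countably many measures to which Proposition \ref{prop:free} is applied below converge jointly in law. By Skorokhod's theorem we may assume almost sure convergence. The flows then depend on $N$ and converge locally uniformly, which allows us to pass to the limit in images under $z(c)$ and $z'(c)$. We denote limits by dropping $N$.

Lemma \ref{lem:sample}, with $K\to\infty$, shows that $g_{t,t}$ has a density for $t\in\cD$, and hence for all $t$. Call it $f_t^\sharp$. The limit of $\mu^N_t$ is $f_t=f^\sharp_t\circ\Phi_t^{-1}$. Both $f^\sharp$ and $f$ are continuous in $L^1$, and $\sup_t\br{f_t,|z|^2}<\infty$. Proposition \ref{prop:iso}(a) also gives, almost surely,
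\begin{equation}\label{close}
\lim_{h\to0}\ \sup_{s\le u\le t\le s+h}\|f_u^\sharp-g_{s,t}\|_{L^1}=0 .
\end{equation}

\subsection{The collision measure}

Write $t(c)$ for the time coordinate of $c$, and let $q=f(t,x,v)f(t,x,v_*)\dd c$. This measure is $\sigma$-finite, but it is not known to be locally finite.

\begin{prop}\label{prop:q}
Almost surely, $q_h$ increases to $q$ as $h\downarrow0$. Moreover, for $s\le r$,
\begin{equation}\label{qhs}
q_{h,s}\le g_{s,r}(z(c))\,f^\sharp_{t(c)}(z_*(c))\dd c\quad\text{on }\{t(c)>r\}.
\end{equation}
\end{prop}

\begin{proof}
We use the following observation twice. If functions of $(t,z)$ converge in $L^1$, then along a subsequence their compositions with $c\mapsto(t(c),z(c))$ and $c\mapsto(t(c),z_*(c))$ converge $\mathrm dc$-almost everywhere.

\emph{Upper bounds.} Let $r'\ge s$. An $h$-isolated collision in $(r',r'+h)$ is a contact of the free paths issued from the configuration at time $r'$, and each particle has at most one such collision. Apply Proposition \ref{prop:free} with both times equal to $r'$, with $\tilde S=\cG_{r',K}$, and with $S$ the set of its members that have no collision in $(s,r']$. The collisions involving a particle outside $\cG_{r',K}$ have expected mass at most $C/\log K$. Letting $K\to\infty$ gives
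\[
q_{h,s}\le g_{s,r'}(z(c))\,f^\sharp_{r'}(z_*(c))\dd c\quad\text{on }\{r'<t(c)<r'+h\}.
\]
For $r'\ge r$ we have $g_{s,r'}\le g_{s,r}$. Let $r'$ increase to $t(c)$ along finer and finer grids. The continuity of $f^\sharp$ yields \eqref{qhs}. Since $q_h=q_{h,r'}$ on $\{r'<t(c)<r'+h\}$, the choice $s=r'$ gives $q_h\le q$ in the same way.

\emph{Lower bound.} Fix $s<t$ and $K$. Let $\varphi\ge0$ be continuous, with compact support $\cK$ in $\{s<t(c)<t,\ (v-v_*)\cdot\omega>0\}$. Put $r_l=s+lh$. Let $S_l$ be the set of members of $\cG_{s,K}$ with no collision in $(s,r_l]$. A \emph{candidate} is a contact $c\in\cK$, with $r_l<t(c)<r_{l+1}$ for some $l$, of the free paths issued at time $s$ from two members of $S_l$.

Let $g^K_{s,t}$ be the limit of the part of $g^N_{s,t}$ that comes from $\cG_{s,K}$. For $r_l\le t$, the limiting density of $S_l$ is at least $g^K_{s,t}$. The set $S_l$ is $\cF_{r_l}$-measurable, so Proposition \ref{prop:free} applies with $r=r_l$. Summing over $l$,
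\begin{equation}\label{cand}
\liminf_N\frac1N\sum_{\text{candidates}}\varphi(c)\ge\int\varphi\,g^K_{s,t}(z(c))\,g^K_{s,t}(z_*(c))\dd c .
\end{equation}

Take $h$ so small that $s+h<t(c)<T-h$ on $\cK$ and that Lemma \ref{lem:geom}(iii) applies on $\cK$. Let $I$ be the pair forming a candidate $c$. Its free paths are its true paths up to time $r_l$, so they are not at distance $\eps$ before then. By Lemma \ref{lem:geom}(iii) the same holds on $(r_l,t(c))$. Hence $r_I=t(c)$. Also $\theta_I>r_l>r_I-h$. If $I$ is not $h$-critical relative to $s$, it follows that $\theta_I>r_I+h$ and that $I$ does not rebound. The candidate is then a true collision, and it is $h$-isolated.

Choose a maximal family of disjoint $h$-critical pairs, and let $J$ be its union. Every critical pair meets $J$. The number of candidates that are not $h$-isolated collisions is therefore at most
\[
\sum_{i\in J\cap\cG_{s,K}}d_i\le|J|^{1/2}\Big(\sum_{i\in\cG_{s,K}}d_i^2\Big)^{1/2}.
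\]
The $d_i$ do not depend on $h$. By \eqref{degree} and Proposition \ref{prop:iso}(b), this number is negligible. It follows that $\sup_h\br{q_h,\varphi}$ is almost surely at least the right side of \eqref{cand}.

As $K\to\infty$, $\E\|g_{s,t}-g^K_{s,t}\|_{L^1}\to0$. Hence
\[
\sup_hq_h\ge g_{s,t}(z(c))\,g_{s,t}(z_*(c))\dd c\quad\text{on }\{s<t(c)<t\}.
\]
Apply this on the intervals of finer and finer partitions of $[0,T]$. By \eqref{close}, $\sup_hq_h\ge q$.
\end{proof}

\section{Proof of Main Result}\label{sec:proof}

\subsection{The mild equation}\label{sec:mild}

The bound on the second moment makes $\nu(f)$ locally integrable on $[0,T]\times\X$. So $\nu^\sharp=\nu(f)^\sharp$ is integrable in time for almost every label.

Let $s\le r\le t$. The measure $g^N_{s,r}-g^N_{s,t}$ records the particles whose first collision after $s$ lies in $(r,t]$. By Proposition \ref{prop:iso}(c), up to a negligible number of particles it is the image under $z(c)$ of $\1_{(r,t]}q^N_{h,s}$. Let $N\to\infty$, use \eqref{qhs}, and let $h\to0$. This gives
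\[
g_{s,r}-g_{s,t}\le g_{s,r}\int_r^t\nu^\sharp\dd u .
\]
Iterating over fine partitions of $[s,T]$, we obtain $f_T^\sharp\ge g_{s,T}\ge f_s^\sharp\exp(-\int_0^T\nu^\sharp)$. By continuity in $L^1$, the inequality between the outer terms holds for every $s\in[0,T]$. Thus $f^\sharp$ is essentially bounded in time along almost every free path, and
\begin{equation}\label{loss}
\int_0^T\B^-(f,f)^\sharp\dd u<\infty\quad\text{for almost every label.}
\end{equation}

Now put $\ell_{s,t}=f_s^\sharp-g_{s,t}$ and $\gamma_{s,t}=f_t^\sharp-g_{s,t}$. The first records the labels just before the first collisions in $(s,t]$, and the second the labels just after the last ones. For a measure $\lambda$ on $\cC$, let $\lambda^-[s,t]$ and $\lambda^+[s,t]$ be the images of $\1_{(s,t)}\lambda$ under $z(c)$ and $z'(c)$. If $t-s<h$, then
\begin{equation}\label{sandwich}
q_h^-[s,t]\le\ell_{s,t}\le q^-[s,t],\qquad q_h^+[s,t]\le\gamma_{s,t}\le q^+[s,t].
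\end{equation}
The lower bounds hold because an $h$-isolated collision in $(s,t)$ is the only collision of its partners in $[s,t]$. The upper bounds follow from Proposition \ref{prop:iso}(c), for first and last collisions respectively, and from $q_{h'}\le q$ for all $h'$.

Sum \eqref{sandwich} over a partition of $[0,t]$ with mesh less than $h$. The sum of the $\gamma$'s minus the sum of the $\ell$'s is $f^\sharp_t-f_0$. As $h\to0$, Proposition \ref{prop:q} shows that the two sums converge almost everywhere to the densities of $q^+[0,t]$ and $q^-[0,t]$. The map $(v,v_*,\omega)\mapsto(v',v_*',-\omega)$ preserves $\mathrm dc$, so these densities are $\int_0^t\B^\pm(f,f)^\sharp\dd u$. The loss term is finite by \eqref{loss}. Hence the gain term is finite too, and
\[
f_t^\sharp=f_0+\int_0^t\B(f,f)^\sharp\dd u .
\]
This extends from $t\in\cD$ to all $t$ by continuity. So $f$ is a mild solution.

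\subsection{Renormalization and the a priori estimates}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:smooth}]
The chain rule along free paths gives
\[
\int_0^T\frac{\B^+(f,f)^\sharp}{1+f^\sharp}\dd t\le\log(1+f_T^\sharp)+\int_0^T\nu^\sharp\dd t .
\]
Hence $(1+f)^{-1}\B^\pm(f,f)$ are locally integrable. For admissible $\Gamma$ it also gives
\[
\Gamma(f_t)^\sharp=\Gamma(f_0)+\int_0^t(\Gamma'(f)\B(f,f))^\sharp\dd s .
\]
For the smooth force, this is the renormalized equation.

For the Brownian force, the increments of $\beta$ after time $t$ are independent of $(\mu^N,\beta)$ up to time $t$. This passes to the limit, so the $\beta_k$ are Brownian motions for the completed filtration of $(f,\beta)$. Suppose that an adapted process satisfies $w^\sharp_t=w_0+\int_0^tS^\sharp\dd s$, with $w_0$ and $S$ almost surely locally integrable. Apply It\^o's formula to $w_t^\sharp(z)\varphi(\Phi_t(z))$, with $\varphi\in C_c^\infty$, and integrate in $z$. We get
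\begin{equation}\label{ito}
\mathrm d\br{w,\varphi}=\big(\br{S,\varphi}+\br{w,v\cdot\nabla_x\varphi+\cL\varphi}\big)\dd t+\br{w,\sigma_k\cdot\nabla_v\varphi}\dd\beta_k .
\end{equation}
The stochastic Fubini theorem \cite{Ve} requires the square root of the quadratic variation to be almost surely integrable in $z$. This holds because $\sup_t|w_t^\sharp|$ is locally integrable and only a random compact set of labels contributes. Taking $w=\Gamma(f)$ gives part 3 of Definition \ref{def:sol}.

Local conservation of mass holds exactly for $\mu^N$. So does \eqref{energy}, with equality and with $\mu_0^N$ in place of $f_0$. The test functions inside the time integrals grow at most linearly in $v$, so these integrals pass to the limit by (F1). For the stochastic integrals we use \cite[Theorem 2.2]{KP} for each $k$, and $\sum_k\|\sigma_k\|_\infty^2<\infty$ for the tail of the series. The left side of \eqref{energy} is lower semicontinuous, and the initial energies converge.

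It remains to prove \eqref{entropy}. Let $\mathcal P_A$ be the compact set of probability measures with second moment at most $A$. On $\mathcal P_A$ the map $\mu\mapsto\br{\mu,|z|}$ is continuous, and $H(\mu)=\int\mu\log\mu$ is lower semicontinuous. Apply Sanov's upper bound to the probability density proportional to $e^{-|z|}$. It shows that each $\mu\in\mathcal P_A$ with $H(\mu)>H_0$ has a neighborhood $\mathcal U$ such that the configurations with empirical measure in $\mathcal U\cap\mathcal P_A$ have Lebesgue measure $o(e^{-H_0N})$. Since $F^t_N\le2e^{H_0N}$, we get $\P(\mu_t^N\in\mathcal U,\ \En<A)\to0$. Pass to the limit jointly with $\En$, use a countable cover, and let $A\to\infty$. This gives $H(f_t)\le H_0$ almost surely for $t\in\cD$, and then for all $t$ by lower semicontinuity.

Finally, $\int f|\log f|\le\int f\log f+C(1+\br{f,|z|^2})$. Together with the moment bounds on $\En$, this gives part 4 of Definition \ref{def:sol}.
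\end{proof}

\subsection{Weak--strong uniqueness}

\begin{proof}[Proof of Corollary \ref{cor}]
The argument is the classical weighted $L^1$ estimate for hard spheres. Let $(f,\beta)$ be a limit point, and regard $u$ and $\tau$ as functions of $\beta$. We work on $[0,\tau]$. Put
\[
w=(u-f)_+,\qquad m=1+|v|^2,\qquad\lambda_t=1+\Big\|\int(1+|v|^3)u_t\dd v\Big\|_{L^\infty_x}.
\]
Along free paths, $w$ has derivative $S=\1_{u>f}(\B(u,u)-\B(f,f))$. Since $f\ge u-w\ge0$,
\[
S\le\bar S:=\B^+(w,u)+\B^+(u,w)-w\,\nu(u)+u\,\nu((f-u)_+).
\]
Each term of $m\bar S$ is integrable on $[0,\tau]\times\X$. Since $\int_0^tS^\sharp=w_t^\sharp\ge0$, the function $S$ is integrable as well. Mass and energy are conserved in a collision, so the first three terms of $\br{\bar S,m}$ add up to $\br{u\,\nu(w),m}$. Therefore
\[
\br{\bar S,m}=\br{u\,\nu(|f-u|),m}\le C\lambda_tD_t,\qquad D_t=\br{|f_t-u_t|,m}.
\]

Use \eqref{ito} with compactly supported cutoffs of $m$, replace $S$ by $\bar S$, and remove the cutoffs using the third moment of $u$. As $|\cL m|\le Cm$, we find that $\br{w_t,m}$ is at most $C\int_0^t\lambda D\dd s$ plus a continuous local martingale starting from zero. In the same way, $u$ conserves mass and satisfies \eqref{energy} with equality. So $\br{f_t-u_t,m}$ obeys a bound of the same form.

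Now $D=2\br{w,m}+\br{f-u,m}$. Thus $0\le D_t\le Y_t$, where $Y_t-C\int_0^t\lambda D\dd s$ is a continuous local martingale starting from zero. The process $Y_t\exp(-C\int_0^t\lambda\dd s)$ is a nonnegative local supermartingale starting from zero, and hence vanishes. So $f=u$ on $[0,\tau]$ for every limit point.

The law of $\beta$ does not depend on $N$. Joint convergence in law therefore implies convergence of the expectations of bounded functionals that are measurable in $\beta$ and continuous in the path. Apply this to $\min(1,\sup_{t\le\tau}\operatorname{dist}(\mu^N_t,u_t))$, which is continuous at continuous paths, for a distance metrizing weak convergence. Its expectation tends to zero along a subsequence of every subsequence.
\end{proof}

\appendix

\section{The hard sphere flow}\label{app:flow}

\begin{proof}[Proof of Lemma \ref{lem:liouville}]
First let all the particles move freely, from data in a compact set. If some pair is at distance $\eps$ with zero normal speed, then at the nearest point of a time grid of mesh $\delta$ its distance is $\eps+o(\delta)$. If two pairs are at distance $\eps$ simultaneously, then at that grid time both distances are $\eps+O(\delta)$. In either case the data lie in a set of measure $(T/\delta)\,o(\delta)$. So the free motions with a grazing or multiple contact form a null set.

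Give the set of times and configurations with one pair in contact the flux measure, that is, $\eps^{d-1}\mathrm dc$ times Lebesgue measure in the other particles. By Lemma \ref{lem:geom}(i), the map from an incoming contact configuration to the free motion through it is measure preserving on every set on which it is injective. By time reversal the same holds for outgoing configurations. Elastic reflection is a bijection from incoming to outgoing configurations which preserves the flux measure.

Split the initial data into countably many pieces according to rational times that separate the successive collisions. By induction on $l$, on each piece the map from the data to the $l$-th collision preserves measure, and so does the map to the free motion that follows it. In particular, almost no datum ever reaches the null set found above. The motion can be retraced backwards uniquely. Hence the maps to the $l$-th collision, and to the configuration at time $t$, are globally injective and measure preserving. For the same reason the images of the collision maps for different $l$ are disjoint.

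The flux measure of $\{\sum_i|z_i|^2\le R\}$ is finite. So the number of collisions that occur before the motion leaves this set is an integrable function of the data, and is finite almost everywhere.
\end{proof}

\section{The sampling lemma}\label{app:cut}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
Let $\mathcal U=-\mathcal U$ be a class of functions, $I$ a set of indices, and $\epsilon_\alpha$ independent signs. Symmetrization and the contraction principle \cite[Theorem 4.12]{LT} give
\begin{equation}\label{symm}
\E\sup_{u\in\mathcal U}\sum_{\alpha\in I}|u(\xi_\alpha)|\le|I|\sup_{u\in\mathcal U}\|u\|_{L^1(M)}+C\,\E\sup_{u\in\mathcal U}\sum_{\alpha\in I}\epsilon_\alpha u(\xi_\alpha).
\end{equation}

A sum over $\alpha\ne\alpha'$ is four times the average, over all $I\subset\{1,\dots,m\}$, of the sum over $\alpha\in I$ and $\alpha'\notin I$. Fix $I$. Condition on the points outside $I$, and apply \eqref{symm} to the functions $u_{\tilde a}=\sum_{\alpha'\notin I}\tilde a_{\alpha'}U(\cdot,\xi_{\alpha'})$. The expectation of the last term is
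\[
C\sum_{\alpha'\notin I}\E\Big|\sum_{\alpha\in I}\epsilon_\alpha U(\xi_\alpha,\xi_{\alpha'})\Big|\le Cm^{3/2}\|U\|_2 .
\]
By duality, $\sup_{\tilde a}\|u_{\tilde a}\|_{L^1(M)}=\sup_{|g|\le1}\sum_{\alpha'\notin I}|u^g(\xi_{\alpha'})|$, where $u^g=\int g(z)U(z,\cdot)\dd M(z)$. A second application of \eqref{symm} bounds the expectation of this quantity by
\[
|I^c|\,\|U\|_\square+C\,\E\Big\|\sum_{\alpha'\notin I}\epsilon_{\alpha'}U(\cdot,\xi_{\alpha'})\Big\|_{L^1(M)}\le|I^c|\,\|U\|_\square+Cm^{1/2}\|U\|_2 .
\]
Since $4|I||I^c|\le m^2$, the first estimate follows.

Let $R_\alpha=\sum_{\alpha'\ne\alpha}(|U(\xi_\alpha,\xi_{\alpha'})|+|U(\xi_{\alpha'},\xi_\alpha)|)$. Resampling $\xi_\alpha$ changes $\|U\|_\xi$ by at most $m^{-2}$ times the sum of the old and new values of $R_\alpha$. Also $\E R_\alpha^2\le m^2\|U\|_*^2+4m\|U\|_2^2$. The Efron--Stein inequality gives the second estimate.
\end{proof}

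\end{document}
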